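\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[A converse to Smith theory for real forms of affine space]{Algebraic models of $2$-complexes and a converse to Smith theory for real forms of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite $2$-dimensional complex has the homotopy type of the real locus of a real form of an affine space if and only if it is acyclic modulo $2$. All these homotopy types occur among the real forms of the single variety $\A^{26}$.
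\end{abstract}

\maketitle

\section*{Introduction}

A real form of the affine space $\A^n$ is a real algebraic variety $X$ whose complexification $X_\C$ is isomorphic to $\A^n_\C$. Its real locus $X(\R)$ is the fixed set of an anti-regular involution of $\C^n$. By Smith theory it is therefore \emph{acyclic modulo $2$}: it has the $\Z/2\Z$-homology of a point. For cellular involutions of finite contractible complexes, a theorem of Jones \cite{Jo71} says that this is the only restriction on the fixed set. One expects real structures to be much more rigid. For $n\leq2$, the only real form of $\A^n$ is $\A^n_\R$ by a theorem of Kambayashi \cite{Kam75}. For $n\geq3$, even the existence of another one is a long-standing question, see \cite{BBP23,Sa26}.

Varieties with infinitely many real forms are by now known in several classes. Projective examples are due to Lesieutre \cite{Le18}, Dinh--Oguiso \cite{DO19} and Dinh--Oguiso--Yu \cite{DOY23}, and Bot \cite{Bot21} found an affine surface with uncountably many. The examples closest to our subject are those of Dubouloz, Freudenburg and Moser-Jauslin \cite{DFM21}, who showed that every real plane bundle over the $2$-sphere is the real locus of a real form of $\mathbb{S}^2\times\A^2_\R$. These real loci all have the same homotopy type, and only two of the forms remain distinct after multiplication by $\A^1_\R$.

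This leaves open to what extent the complexification controls the homotopy type of the real locus. We settle this for affine spaces and $2$-dimensional homotopy types: Smith theory gives the only constraint.

\begin{thm}\label{thm:Main1}
Let $n\geq26$. A finite CW-complex of dimension at most $2$ is homotopy equivalent to the real locus of a real form of $\A^n$ if and only if it is acyclic modulo $2$.
\end{thm}

In particular $\A^{26}$ has infinitely many real forms, which stay pairwise non-isomorphic after multiplication by any affine space. Since the dimension does not depend on the complex, the fundamental groups of the real loci of this one variety are already very diverse:

\begin{thm}\label{thm:Main2}
For every $n\geq26$, the following hold:

a) If $M$ is a closed $3$-manifold with the $\Z/2\Z$-homology of $S^3$, then the complement of a point in $M$ is homotopy equivalent to the real locus of a real form of $\A^n$.

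b) A finitely generated group is a quotient of $\pi_1(X(\R))$ for some real form $X$ of $\A^n$ if and only if it has no subgroup of index $2$.
\end{thm}

A $2$-complex which is acyclic modulo $2$ is, up to homotopy, the mapping cone of a self-map of a bouquet of circles. We model this self-map by an endomorphism $\varphi$ of a smooth real hypersurface $\{f=0\}\subset\A^5_\R$, and extend $\varphi$ to an endomorphism $s$ of the hypersurface
\[
T=\{f=w_1^2+\cdots+w_8^2\}\subset\A^{13}_\R .
\]
For our choice of $f$, adding the sum of squares does not change the homotopy type of the real locus. Over $\C$ the quadratic form splits, so that the same operation is an iterated suspension. Commutators disappear after suspension, and so do certain signs because $-1$ is a square in $\C$. As a result $s_\C$ can be brought to the identity by polynomial changes of coordinates. The affine modification of $\A^{13}\times\A^{13}$ centered at the graph of $s$ is then an affine space over $\C$, while its real locus is homotopy equivalent to the mapping cone.

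Several ingredients have earlier sources. Affine modifications and the suspensions $uv=f$ were studied by Kaliman and Zaidenberg \cite{KZ99}; for the homotopical meaning of the latter see \cite{ADO23}. Modifications with nonstandard centers were used by Asanuma \cite{As99}, and they underlie the recent counterexamples to the Cancellation Problem \cite{OAI26,ADWW26}. The framed cycles of \S\ref{subsec:cycles} are a variant of the locally oriented ideals of the theory of Euler class groups \cite{BS00,AF22}. The role of the sign is suggested by Morel's degree with values in the Grothendieck--Witt ring \cite{Mo12}. The proofs below are nevertheless elementary, and use no result of motivic homotopy theory.

Section 1 sets up the modifications and suspensions that we need. The endomorphism $\varphi$ is built in Section 2. In Section 3 we show that two further suspensions turn algebraic homotopies into changes of coordinates, and we deduce Theorem \ref{thm:Main1}. Examples and the proof of Theorem \ref{thm:Main2} are given in Section 4.

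\section{Preliminaries}

The base field $\mathbf{k}$ is $\R$ or $\C$, and real loci carry the Euclidean topology. If $X$ is a real form of $\A^n$, then $X(\R)$ is the fixed set of a smooth involution of $\R^{2n}$, hence is acyclic modulo $2$ \cite[Chapter III]{Br72}. This gives the necessity in Theorem \ref{thm:Main1}.

Two morphisms $Y\to Y'$ are \emph{$\A^1$-homotopic} if they are joined by a finite chain of morphisms $Y\times\A^1\to Y'$. The coordinate on $\A^1$ is denoted by $\lambda$. For $n\geq2$, the groups $\mathrm{SL}_n(\C)$ and $\mathrm{SO}_{2n}(\C)$ are generated by unipotent elements. So any two elements of one of these groups are the values at $0$ and $1$ of a morphism from $\A^1_\C$ to the group, which we call a \emph{path}.

\subsection{Affine modifications along graphs}\label{subsec:modif}

Let $A=\A^m_{\mathbf{k}}$ and let $T=\{Q=0\}\subset A$ be a smooth hypersurface. By this we always mean that $Q$ and its partial derivatives generate the unit ideal. Write $(p,q)$ for the points of $A\times A$ and put $t=Q(p)$. For an endomorphism $s$ of $T$, let $I_s$ be the ideal of the graph
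\[
\Gamma_s=\{(s(q),q),\ q\in T\}\subset T\times A\subset A\times A,
\]
and let
\[
X(s)=\Spec\big(\OO(A\times A)[I_s/t]\big)
\]
be the affine modification of $A\times A$ with divisor $\{t=0\}$ and center $\Gamma_s$. Its formation commutes with complexification, and the morphism $X(s)\to A\times A$ is an isomorphism over $\{t\neq0\}$.

Near a point of $\Gamma_s$ we have $I_s=(t,z_1,\ldots,z_m)$, where $dt,dz_1,\ldots,dz_m$ are linearly independent. There $X(s)$ is given by the equations $ty_i=z_i$ in new variables $y_1,\ldots,y_m$. It follows that $X(s)$ is smooth, that $dt$ does not vanish along $\{t=0\}\subset X(s)$, and that this divisor is a bundle of affine spaces over $\Gamma_s\simeq T$.

\begin{lem}\label{lem:real-locus}
Let $\mathbf{k}=\R$ and put $A_\pm=\{\pm Q\geq0\}\subset\R^m$. If $A_-$ is contractible, then $X(s)(\R)$ is homotopy equivalent to the mapping cone of $s:T(\R)\to T(\R)\subset A_+$.
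\end{lem}

\begin{proof}
The sets $X_\pm=\{\pm t\geq0\}\subset X(s)(\R)$ are manifolds with common boundary $X_0=\{t=0\}$. So $X(s)(\R)$ is the homotopy pushout of $X_-\leftarrow X_0\to X_+$. The first projection maps $X_\pm$ to the manifold with boundary $A_\pm$. On the interiors it is the projection $\{\pm Q>0\}\times\R^m\to\{\pm Q>0\}$, so it is a homotopy equivalence. Its restriction to $X_0$ is the bundle projection $X_0\to T(\R)$, also a homotopy equivalence, followed by $s$. Thus $X(s)(\R)$ is homotopy equivalent to the homotopy pushout of $A_-\stackrel{s}{\leftarrow}T(\R)\stackrel{s}{\to}A_+$.
\end{proof}

Consider the group of automorphisms of $A\times A$ of the form $(p,q)\mapsto(e_q(p),\theta(q))$, where $\theta$ is an automorphism of $A$, $Q\circ\theta=Q$ and $Q(e_q(p))=Q(p)$. We call two endomorphisms $s$ and $s'$ of $T$ \emph{equivalent}, and write $s\approx s'$, if some element of this group maps $\Gamma_s$ onto $\Gamma_{s'}$. Concretely, we may replace $s$ by $s\circ\theta$. We may also replace it by $q\mapsto e_q(s(q))$, where $e_q$ is an automorphism of $A$ which preserves $Q$ and depends, as does its inverse, polynomially on $q\in A$.

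\begin{lem}\label{lem:trivial}
If $s\approx\id_T$, then $X(s)\simeq\A^{2m}_{\mathbf{k}}$.
\end{lem}

\begin{proof}
The above automorphisms preserve $t$, so $X(s)\simeq X(\id_T)$. The ideal $I_{\id}$ is generated by $t$ and the $q_i-p_i$. The coordinate ring of $X(\id_T)$ is therefore generated by the $2m$ algebraically independent functions $p_i$ and $(q_i-p_i)/Q(p)$.
\end{proof}

\subsection{Suspensions}

Let $Z=\{f(\xi)=0\}\subset\A^m_\C$ be a smooth hypersurface. Its \emph{$n$-fold suspension} is the smooth hypersurface
\[
S^nZ=\{f(\xi)-u\cdot v=0\}\subset\A^m_\C\times\A^n_\C\times\A^n_\C,\qquad u\cdot v=u_1v_1+\cdots+u_nv_n.
\]
Equivalence of endomorphisms of $S^nZ$ refers to the equation $Q=f-u\cdot v$. The subscheme $\{u=0\}$ of $S^nZ$ is $Z\times\A^n_\C$.

An \emph{$n$-fold suspension} of an endomorphism $\varphi$ of $Z$ is an endomorphism of $S^nZ$ with components $(\xi',u,v')$ such that $\xi'=\varphi(\xi)$ on $\{u=0\}$. For instance, a polynomial extension $\tilde\varphi:\A^m_\C\to\A^m_\C$ of $\varphi$ satisfies $f\circ\tilde\varphi=\sigma f$ for some polynomial $\sigma$, and $(\tilde\varphi,u,\sigma v)$ is a suspension of $\varphi$. The next lemma shows in particular that the choice of a suspension does not matter.

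\begin{lem}\label{lem:rigid}
Let $(\xi',u',v')$ and $(\xi'',u',v'')$ be endomorphisms of $S^nZ$. Assume that $\{u'=0\}$ has codimension $n$ in $S^nZ$ and that $\xi'\equiv\xi''$ modulo $(u'_1,\ldots,u'_n)$. Then the two endomorphisms are equivalent and $\A^1$-homotopic.
\end{lem}

\begin{proof}
Write $\xi''=\xi'+\sum u_i'\eta_i$, where the $\eta_i$ are vectors of polynomials on the ambient space. For a vector $\eta$, the substitution
\begin{equation}\label{eq:shear}
\xi\mapsto\xi+u_i\eta,\qquad v_i\mapsto v_i+\frac{f(\xi+u_i\eta)-f(\xi)}{u_i}
\end{equation}
is an automorphism preserving $Q$, with inverse given by $-\eta$. Applying these successively with $\eta=\eta_i(q)$, we reduce to the case $\xi'=\xi''$. Then $u'\cdot(v''-v')=0$. Since $S^nZ$ is smooth, the hypothesis on the codimension makes the Koszul complex of $u'$ exact in positive degrees. So $v''=v'+Bu'$ for an alternating matrix $B$ of polynomials, and the automorphism $v\mapsto v+B(q)u$ preserves $Q$. This proves the equivalence. Multiplying the $\eta_i$ and $B$ by $\lambda$ gives the homotopy.
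\end{proof}

\section{Algebraic models of $2$-complexes}

This section is devoted to the following result.

\begin{prop}\label{prop:model}
Let $K$ be a finite CW-complex of dimension at most $2$ which is acyclic modulo $2$. There exist a homogeneous polynomial $F\in\R[x_1,x_2]$ and an endomorphism $\varphi$ of the smooth real hypersurface
\[
Z=\{aF(x_1,x_2)+by-1=0\}\subset\A^5_\R
\]
with the following properties:

a) The mapping cone of $\varphi:Z(\R)\to Z(\R)$ is homotopy equivalent to $K$.

b) The $2$-fold suspensions of $\varphi_\C$ are $\A^1$-homotopic to the identity of $S^2Z_\C$.
\end{prop}

\subsection{Encoding a presentation by binary forms}\label{subsec:encoding}

Being connected, $K$ is homotopy equivalent to the mapping cone of a map between two finite bouquets of circles. Acyclicity modulo $2$ means that the two bouquets have the same number $k$ of circles, which we may assume positive, and that the induced matrix on $H_1$ has odd determinant. Composing with homotopy self-equivalences of the bouquets does not change the homotopy type of the cone, and these realize every element of $\mathrm{GL}_k(\Z)$. So we can make the matrix diagonal and, by changing signs, make its diagonal entries congruent to $1$ modulo $4$. Thus $K$ is homotopy equivalent to the complex of a presentation
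\begin{equation}\label{eq:pres}
\langle\gamma_1,\ldots,\gamma_k\mid\gamma_1W_1,\ldots,\gamma_kW_k\rangle
\end{equation}
in which the exponent sum of each $\gamma_i$ in each word $W_j$ is divisible by $4$. We add a word $W_0$ representing the identity of the free group.

By inserting factors $\gamma_i\gamma_i^{-1}$, we arrange that for some $N\geq1$ and all $i$, each of the unreduced words $W_0,\ldots,W_k$ contains exactly $4N$ letters $\gamma_i^{\pm1}$. The number of letters $\gamma_i$ and the number of letters $\gamma_i^{-1}$ in $W_j$ are then both even. Put $L=4Nk$, and fix a map
\[
\iota:\{1,\ldots,L/2\}\to\{1,\ldots,k\}
\]
taking each value $2N$ times. In each word $W_j$, group the letters into pairs of equal letters. We can then label the letters of $W_j$ bijectively by $1,\ldots,L$ so that for every $\nu$:

\smallskip
$(*)$ The letters labelled $2\nu-1$ and $2\nu$ are both equal to $\gamma_{\iota(\nu)}^{\varepsilon}$, where $\varepsilon=1$ if the letter labelled $2\nu-1$ comes later in $W_j$ than the one labelled $2\nu$, and $\varepsilon=-1$ otherwise.
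\smallskip

Let $c_j=(1,j)\in\R^2$ for $0\leq j\leq k$. By interpolation, there are real binary forms $g_1,\ldots,g_L$ of degree $k$ such that $g_l(c_j)\in\{1,\ldots,L\}$ is the position in $W_j$ of the letter labelled $l$. Put $g_0=0$ and
\[
F=\prod_{0\leq l<l'\leq L}(g_l-g_{l'})\cdot\prod_{j=1}^k\big(2x_2-(2j-1)x_1\big).
\]
This defines $Z$. Let $\Omega=\{F\neq0\}\subset\A^2$. We call the connected components of $\Omega(\R)$ \emph{chambers}. They are convex open sectors, and the points $c_0,\ldots,c_k$ lie in pairwise distinct chambers $C_0,\ldots,C_k$.

Finally, writing $x=(x_1,x_2)$, put
\[
h_l=y-F(x)^2g_l(x),\qquad0\leq l\leq L.
\]
These functions are pairwise comaximal in $\OO(Z)$. Indeed, at a common complex zero of $h_l$ and $h_{l'}$ we would have $F^2(g_l-g_{l'})=0$, hence $F=0$ and $y=0$, which is impossible on $Z$.

\subsection{Framed cycles}\label{subsec:cycles}

For $n\geq1$, let $U_n$ be the complement of $\{F=0\}\times\{0\}$ in $\A^2\times\A^n$. We describe morphisms to $U_n$ in the manner of the Pontryagin--Thom construction.

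A \emph{framed cycle} of codimension $n$ on an affine $\mathbf{k}$-variety $Y$ is a finite family of triples $(J_l,\omega_l,\psi_l)$. Here the $J_l$ are pairwise comaximal ideals of $\OO(Y)$, $\omega_l$ is an $n$-tuple of elements of $J_l$ which generate $J_l/J_l^2$, and $\psi_l$ is a morphism from $\Spec(\OO(Y)/J_l)$ to $\Omega$.

By the Chinese Remainder Theorem, there exists $V\in\OO(Y)^n$ with $V\equiv\omega_l$ modulo $J_l^2$ for all $l$. For any such $V$, the ideal $J=\bigcap J_l$ satisfies $J=(V)+J^2$. By Nakayama's lemma, the scheme $\{V=0\}$ is then the disjoint union of the schemes $\Spec(\OO(Y)/J_l)$ and of a \emph{residual} closed subscheme. Choose a morphism $\psi:Y\to\A^2$ which restricts to $\psi_l$ on the former and to the constant $c_0$ on the latter. Then $(\psi,V)$ is a morphism $Y\to U_n$. We say that any morphism obtained in this way \emph{represents} the cycle.

\begin{lem}\label{lem:cycles}
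Any two representatives of a framed cycle on $Y$ are $\A^1$-homotopic. The restrictions to $\lambda=0$ and $\lambda=1$ of a framed cycle on $Y\times\A^1$ have $\A^1$-homotopic representatives.
\end{lem}

\begin{proof}
A representative on $Y\times\A^1$ restricts to representatives at $\lambda=0,1$, so it suffices to prove the first assertion. Given representatives $(\psi^0,V^0)$ and $(\psi^1,V^1)$, complete $V=(1-\lambda)V^0+\lambda V^1$ to a representative of the pull-back of the cycle to $Y\times\A^1$. Its restriction to $\lambda=i$ has the form $(\psi',V^i)$ with $\psi'\equiv\psi^i$ modulo $(V^i)$. The line segment from $(\psi',V^i)$ to $(\psi^i,V^i)$ therefore stays in $U_n$.
\end{proof}

The projections
\[
(x,y):Z\to U_1\quad\textrm{and}\quad\pi=(x,y,u_1,u_2):S^2Z_\C=\{aF+by-u_1v_1-u_2v_2=1\}\to U_{3,\C}
\]
are torsors under vector bundles. So a morphism from an affine variety to the base always lifts, and any two lifts are joined by a line segment. In particular, two endomorphisms of $S^2Z_\C$ are $\A^1$-homotopic as soon as their compositions with $\pi$ are.

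\subsection{Proof of Proposition \ref{prop:model}}

Put $B_\nu=h_{2\nu-1}h_{2\nu}$. Consider the real framed cycle $((h_l),\omega_l,\psi_l)_{0\leq l\leq L}$ of codimension $1$ on $Z$ given by
\begin{equation}\label{eq:cycle}
(\omega_0,\psi_0)=(y,x),\qquad(\omega_{2\nu-1},\psi_{2\nu-1})=(B_\nu,c_{\iota(\nu)}),\qquad(\omega_{2\nu},\psi_{2\nu})=(-B_\nu,c_{\iota(\nu)}).
\end{equation}
Let $(\psi,V):Z\to U_1$ be a representative and let $\varphi:Z\to Z$ be a lift of it.

\begin{proof}[Proof of a)]
The projection $Z(\R)\to U_1(\R)$ is a homotopy equivalence with a smooth section. The space $U_1(\R)\subset\R^3$ consists of the half-spaces $\{y>0\}$ and $\{y<0\}$, which communicate through the walls $C\times\{0\}$, one for each chamber $C$. So it is homotopy equivalent to a bouquet of circles $\gamma_C$ indexed by the chambers $C\neq C_0$. To read off the class of a loop, one writes $\gamma_C$ for each upward crossing and $\gamma_C^{-1}$ for each downward crossing of such a wall, and one ignores the wall $C_0\times\{0\}$. We identify $\gamma_{C_j}$ with $\gamma_j$.

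Choose a point $c_C$ in each chamber, with $c_{C_j}=c_j$. The generator $\gamma_C$ is represented by the rectangle based at $(c_0,-R)$ with successive vertices $(c_C,-R)$, $(c_C,R)$ and $(c_0,R)$. For large $R$, no $h_l$ vanishes on its horizontal sides. Lift this rectangle to $Z(\R)$ by the section and apply $(\psi,V)$. The residual subscheme is mapped into the wall $C_0\times\{0\}$, so only the zeros of the $h_l$ on the two vertical sides contribute to the resulting word.

On the vertical line over $c=c_C$, run upward, $h_l$ vanishes exactly once, at height $F(c)^2g_l(c)$. Since $V\equiv\omega_l$ modulo $h_l^2$, the derivative of $V$ along the line at this point is $\partial\omega_l/\partial y$. For $l=0$ it equals $1$, and the crossing contributes $\gamma_C$, or nothing if $C=C_0$. For both $l=2\nu-1$ and $l=2\nu$, it equals
\[
F(c)^2\big(g_{2\nu-1}(c)-g_{2\nu}(c)\big)\neq0,
\]
and the crossing contributes $\gamma_{\iota(\nu)}^{\pm1}$, according to the sign of this number.

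By $(*)$ and the choice of the $g_l$, the line over $c_0$ thus reads $W_0=1$, and the line over $c_j$ reads $\gamma_jW_j$ for $1\leq j\leq k$. Hence $\varphi$ sends $\gamma_j$ to $\gamma_jW_j$. It sends each remaining generator $\gamma_C$ to $W'_C\gamma_CW''_C$, for some words $W'_C$ and $W''_C$ in $\gamma_1,\ldots,\gamma_k$. The mapping cone is homotopy equivalent to the complex of the presentation having these images as relators. Each remaining generator occurs once in its own relator and nowhere else, so this complex collapses onto that of \eqref{eq:pres}.
\end{proof}

\begin{proof}[Proof of b)]
We work over $\C$ and put $Y=S^2Z_\C$. A point of $Y$ with $u\cdot v=0$ lies over $Z_\C$, so at most one of the $h_l$ vanishes there. The ideals $J_l=(h_l,u_1,u_2)$ are therefore pairwise comaximal, and
\[
\mathcal{C}=\big(J_l,(\omega_l,u_1,u_2),\psi_l\big)_{0\leq l\leq L}
\]
is a framed cycle of codimension $3$ on $Y$.

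The composition of a suspension of $\varphi_\C$ with $\pi$ has the form $(\tilde\psi,\tilde V,u)$, where $(\tilde\psi,\tilde V)=(\psi,V)$ on $\{u=0\}=Z_\C\times\A^2_\C$. Write $\tilde V-\omega_l\equiv u\cdot\eta_l$ modulo $h_l^2$, and choose $\eta\in\OO(Y)^2$ congruent to $\eta_l$ modulo $J_l$ for all $l$. Then $(\tilde\psi,\tilde V-\lambda u\cdot\eta,u)$ is a homotopy in $U_{3,\C}$ from this composition to a representative of $\mathcal{C}$.

On the other hand, $\pi$ itself represents the cycle which consists only of the member $l=0$ of $\mathcal{C}$. By Lemma \ref{lem:cycles}, it suffices to remove the other members by deformations over $\A^1$. We remove the two members $2\nu-1$ and $2\nu$, for one $\nu$ at a time. Their maps to $\Omega$ remain equal to the constant $c_{\iota(\nu)}$, and all other members are left unchanged.

First, a path in $\mathrm{SL}_3(\C)$ changes the framing $(-B_\nu,u_1,u_2)$ of $J_{2\nu}$ into $(B_\nu,-u_1,u_2)$. Next, choose a path in the special orthogonal group of the form $u\cdot v$, from the element which changes the signs of $u_1$ and $v_1$ to the identity. Let $u^\lambda$ be the pull-back of $u=(u_1,u_2)$ by this path, and consider the ideal $(h_{2\nu},u^\lambda)$ on $Y\times\A^1$. On its zero set we have $u\cdot v=0$. So it is comaximal with the other members and with $h_{2\nu-1}$, and $(B_\nu,u^\lambda)$ is a framing of it. At $\lambda=1$, both $J_{2\nu-1}$ and $J_{2\nu}$ carry the framing $(B_\nu,u_1,u_2)$. Without changing the representatives, we can now replace these two members by the single ideal $(B_\nu,u_1,u_2)$, framed by these generators.

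Finally, we deform this member successively through the ideals
\[
(B_\nu,\ u_1-\lambda,\ u_2)\qquad\textrm{and}\qquad\big((1-\lambda)B_\nu+\lambda,\ u_1-1,\ u_2\big),
\]
framed by the displayed generators. They are comaximal with the other members, on whose zero sets $u=0$ and $B_\nu\neq0$. The second deformation ends with the unit ideal, which can be discarded.
\end{proof}

\section{Real forms of the affine space $\A^{26}$}

\subsection{From homotopies to changes of coordinates}

In this subsection, $Z=\{f(\xi)=0\}\subset\A^m_\C$ is an arbitrary smooth hypersurface.

\begin{prop}\label{prop:homotopy}
If two endomorphisms of $Z$ are $\A^1$-homotopic, then their $2$-fold suspensions are equivalent.
\end{prop}

The idea is to use one of the suspension coordinates as the parameter of the homotopy. Given a morphism $\Phi:Z\times\A^2_\C\to Z$, extend it to a polynomial map $\Phi(\xi,v)$ with values in $\A^m_\C$. Then $f\circ\Phi=\sigma f$ for some $\sigma\in\C[\xi,v]$, and
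\[
s_\Phi=(\Phi(\xi,v),u,\sigma v)
\]
is an endomorphism of $S^2Z$. By Lemma \ref{lem:rigid}, it is equivalent to every endomorphism $(\xi',u,v')$ such that $\xi'=\Phi$ on $\{u=0\}=Z\times\A^2_\C$.

\begin{lem}\label{lem:switch}
Let $\Phi_0(\xi,v)=\Phi(\xi,0)$. Then $s_\Phi\approx s_{\Phi_0}$.
\end{lem}

\begin{proof}
Since $Z$ is smooth, there is a polynomial vector field $\delta$ on $\A^m_\C$ with $df(\delta)\equiv1$ modulo $f$. Replace the extension $\Phi$ by $\Phi+(1-\sigma)f\,\delta(\Phi)$. By Taylor's formula, we then have $f\circ\Phi\equiv f$ modulo $f^2$. So we may assume that $\sigma=1+\kappa f$ for some polynomial $\kappa$.

Arrange the coordinates $u,v$ into a matrix $M$, and put
\[
M=\begin{pmatrix}u_1&u_2\\-v_2&v_1\end{pmatrix},\quad
\Delta=\begin{pmatrix}1&0\\0&\sigma\end{pmatrix},\quad
E_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
E_-=\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
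\]
Then $Q=f-\det M$ and $s_\Phi=(\Phi,\Delta M)$. The equivalence class of an endomorphism does not change when its matrix component is multiplied, on either side, by a matrix of determinant $1$ with entries in $\C[\xi,u,v]$.

Let $M'$ be a polynomial matrix with $\det M'=f$ on $S^2Z$. The matrix $G=\mathrm{adj}(M')(E_+-I)M'$ has trace and determinant identically zero, so $\det(I-\kappa G)=1$. On $S^2Z$ we have $M'G=f(E_+-I)M'$. Since $\sigma-\kappa f=1$, we obtain
\[
\Delta E_+M'=E_+\,\Delta M'\,(I-\kappa G)\qquad\textrm{and}\qquad
\Delta E_-M'=\begin{pmatrix}1&0\\-\sigma&1\end{pmatrix}\Delta M'.
\]
Hence $(\Phi,\Delta M')\approx(\Phi,\Delta E_\pm M')$. Using this three times gives
\[
s_\Phi\approx(\Phi,\Delta E_+E_-E_+M).
\]
The first row of the last matrix is $(-v_2,v_1)$. In the same way, $s_{\Phi_0}$ is equivalent to an endomorphism with $\xi$-component $\Phi(\xi,0)$ and $u$-component $(-v_2,v_1)$. Since $\Phi(\xi,v)\equiv\Phi(\xi,0)$ modulo $(v_1,v_2)$, Lemma \ref{lem:rigid} applies.
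\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:homotopy}]
Let $H:Z\times\A^1_\C\to Z$ be a morphism. For $\ell\in\OO(Z)[v_1,v_2]$, denote by $[\ell]$ the equivalence class of $s_\Phi$, where $\Phi=H(\xi,\ell)$. We have to show that $[0]=[1]$.

Let $\theta_j$ be the automorphism \eqref{eq:shear} with $i=1$ and with $\eta$ equal to the $j$-th basis vector. It fixes $u$ and acts on $\{u=0\}$ by $(\xi,v_1,v_2)\mapsto(\xi,v_1+\partial_jf,v_2)$. For all $\ell,g\in\OO(Z)$ we therefore have
\[
[\ell]=[\ell+gv_1]=[\ell+g(v_1+\partial_jf)]=[\ell+g\,\partial_jf].
\]
The middle equality comes from composition with $\theta_j$ on the right, and the other two from Lemma \ref{lem:switch}. As the $\partial_jf$ generate the unit ideal of $\OO(Z)$, we conclude that $[0]=[1]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main1}}

Let $K$ be a finite complex of dimension at most $2$ which is acyclic modulo $2$, and let $F$, $Z$ and $\varphi$ be as in Proposition \ref{prop:model}. Write $\xi=(x,y,a,b)$, $P=aF(x)+by$ and $d=\deg F$, so that $Z$ is defined by $f=P-1$.

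We first choose a special extension of $\varphi$ to $\A^5_\R$. Where $P\neq0$, the point $\xi^*=(x,y,a/P,b/P)$ lies on $Z$. Let $(\psi,V,\alpha,\beta)$ be the components of $\varphi$. For $e$ large, and then $r$ large, the formula
\[
\tilde\varphi(\xi)=\big(P^e\psi(\xi^*),\ P^eV(\xi^*),\ P^{2r+1-de}\alpha(\xi^*),\ P^{2r+1-e}\beta(\xi^*)\big)
\]
defines a polynomial map which extends $\varphi$. Since $F$ is homogeneous, $P\circ\tilde\varphi=P^{2r+1}$. Let $\zeta$ be a primitive root of unity of order $2r+1$, let $\tau(z)=\prod_{j=1}^r(z-\zeta^j)$, and let $\bar\tau$ be the polynomial with conjugate coefficients. Then
\[
f\circ\tilde\varphi=\sigma(P)f,\qquad\textrm{where}\quad\sigma(z)=\frac{z^{2r+1}-1}{z-1}=\tau(z)\bar\tau(z).
\]

Now let $A=\A^{13}_\R$, and write its real points as $(\xi,w)\in\R^5\times\C^4$. Put
\[
Q=P-1-|w|^2\qquad\textrm{and}\qquad T=\{Q=0\}.
\]
The real polynomial map $(\xi,w)\mapsto(\tilde\varphi(\xi),\tau(P(\xi))w)$ multiplies $Q$ by $\sigma(P)$, so it restricts to an endomorphism $s$ of $T$. In the complex coordinates $u=\mathrm{Re}\,w+i\,\mathrm{Im}\,w$ and $v=\mathrm{Re}\,w-i\,\mathrm{Im}\,w$, we have
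\[
T_\C=S^4Z_\C\qquad\textrm{and}\qquad s_\C=(\tilde\varphi,\tau(P)u,\bar\tau(P)v).
\]
In particular $T$ is smooth, and \S\ref{subsec:modif} provides a smooth real affine variety $X=X(s)$ of dimension $26$. By the two lemmas below, $X\times\A^{n-26}_\R$ is a real form of $\A^n$ whose real locus is homotopy equivalent to $K$. This proves Theorem \ref{thm:Main1}.

\begin{lem}
The real locus $X(\R)$ is homotopy equivalent to $K$.
\end{lem}

\begin{proof}
Scaling $(a,b)$ to zero is a deformation retraction of $A_-=\{P\leq1+|w|^2\}$ onto the linear subspace $\{a=b=0\}$. So $A_-$ is contractible. The map $(\xi,w)\mapsto(\xi^*,w,Q)$ is a homeomorphism from $A_+$ onto $Z(\R)\times\C^4\times[0,\infty)$, which takes $T(\R)$ to the boundary. Hence the inclusions $Z(\R)\times\{0\}\subset T(\R)\subset A_+$ are homotopy equivalences. The restriction of $s$ to $Z(\R)\times\{0\}$ is $\varphi$. We conclude by Lemma \ref{lem:real-locus} and Proposition \ref{prop:model} a).
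\end{proof}

\begin{lem}
The complexification $X_\C$ is isomorphic to $\A^{26}_\C$.
\end{lem}

\begin{proof}
The endomorphism $s_0=(\tilde\varphi,u,\sigma(P)v)$ of $S^4Z_\C=S^2(S^2Z_\C)$ is a $2$-fold suspension of a $2$-fold suspension of $\varphi_\C$. Proposition \ref{prop:model} b) and Proposition \ref{prop:homotopy}, applied to the hypersurface $S^2Z_\C$, give $s_0\approx\id$. By Lemma \ref{lem:trivial}, it remains to check that $s_\C\approx s_0$.

The exchange $(u,v)\mapsto(v,u)$ has determinant $(-1)^4=1$, so it belongs to the group $\mathrm{SO}_8(\C)$ of the form $u\cdot v$. Composing a path with an interpolation polynomial, we find $g\in\mathrm{SO}_8(\C[z])$ which equals this exchange at the roots of $\tau$ and equals the identity at the roots of $\bar\tau$. Put
\[
D=\mathrm{diag}(\tau I_4,\bar\tau I_4),\qquad D_0=\mathrm{diag}(I_4,\sigma I_4),\qquad g'=D_0^{-1}g^{-1}D.
\]
At every root of $\sigma$, the image of $g^{-1}D$ lies in $\{v=0\}$. These roots are simple, so the last four rows of $g^{-1}D$ are divisible by $\sigma$, and $g'$ has entries in $\C[z]$. Both $D$ and $D_0$ multiply the form $u\cdot v$ by $\sigma$, so $g'$ is orthogonal, and in particular invertible over $\C[z]$.

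Let $\theta$ be the automorphism of $A_\C$ which fixes $\xi$ and acts on $(u,v)$ by $g'(P(\xi))$. For $q\in A_\C$, let $e_q$ be the automorphism which fixes $\xi$ and acts on $(u,v)$ by $g(P(q))$. Both preserve $Q$, and the identity $D=gD_0g'$ says that $s_\C(q)=e_q(s_0(\theta(q)))$. Thus $s_\C\approx s_0$.
\end{proof}

\section{Examples and applications}

\subsection{Some exotic real loci}

\begin{example}\label{exa:Moore}
For the presentation $\langle\gamma\mid\gamma^5\rangle$, take $W_0=\gamma\gamma\gamma^{-1}\gamma^{-1}$ and $W_1=\gamma^4$ in \S\ref{subsec:encoding}. These words are encoded by the linear forms
\[
g_1=2x_1,\qquad g_2=x_1,\qquad g_3=3x_1+x_2,\qquad g_4=4x_1-x_2.
\]
The real locus of the resulting real form of $\A^{26}$ has fundamental group $\Z/5\Z$. More generally, Theorem \ref{thm:Main1} gives for every odd $m\geq1$ a real form $X_m$ of $\A^{26}$ whose real locus is homotopy equivalent to the complex of $\langle\gamma\mid\gamma^m\rangle$.
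\end{example}

\begin{example}
Higman's group \cite{Hi51}
\[
\langle\gamma_i,\ i\in\Z/4\Z\mid\gamma_i^{-1}\gamma_{i+1}\gamma_i=\gamma_{i+1}^2\rangle
\]
is infinite and has no nontrivial finite quotient, and the complex of this presentation is acyclic over $\Z$. So $\A^{26}$ has a real form whose real locus has the integral homology of a point and no nontrivial connected finite covering, and yet is not contractible.
\end{example}

\begin{cor}
Let $Y$ be any real algebraic variety with a real point. Then $Y\times\A^{26}_\R$ has infinitely many real forms whose real loci have pairwise distinct homotopy types.
\end{cor}

\begin{proof}
The varieties $Y\times X_m$, with $X_m$ as in Example \ref{exa:Moore}, are real forms of $Y\times\A^{26}_\R$. If $Y(\R)$ has $c\geq1$ connected components, the first homology group of the real locus of $Y\times X_m$ is $H_1(Y(\R);\Z)\oplus(\Z/m\Z)^c$. As $H_1(Y(\R);\Z)$ is finitely generated, the order of the torsion subgroup determines $m$.
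\end{proof}

\subsection{Proof of Theorem \ref{thm:Main2}}

The complement of a point in a closed connected $3$-manifold $M$ is homotopy equivalent to a finite complex of dimension at most $2$. It is acyclic modulo $2$ when $M$ has the $\Z/2\Z$-homology of $S^3$. So a) follows from Theorem \ref{thm:Main1}.

If $X$ is a real form of $\A^n$, then $H^1(X(\R);\Z/2\Z)=0$, so no quotient of $\pi_1(X(\R))$ has a subgroup of index $2$. Conversely, let $G$ be a group without subgroups of index $2$, generated by $\gamma_1,\ldots,\gamma_k$. The quotient of $G$ by the subgroup generated by the squares is a vector space over $\Z/2\Z$, hence is trivial. So for each $j$ there is a word $W_j$ in the generators, which is a product of squares of words, such that $\gamma_jW_j=1$ in $G$. The group
\[
\langle\gamma_1,\ldots,\gamma_k\mid\gamma_1W_1,\ldots,\gamma_kW_k\rangle
\]
maps onto $G$. The matrix of exponent sums of this presentation is the identity modulo $2$, so its complex is acyclic modulo $2$. By Theorem \ref{thm:Main1}, this group is the fundamental group of the real locus of a real form of $\A^n$, which proves b). \qed

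\medskip

We make no claim that the bound $26$ is optimal. We also do not know whether every finite complex of higher dimension which is acyclic modulo $2$ is homotopy equivalent to the real locus of a real form of some affine space.

\end{document}
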